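\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\tto}{\dashrightarrow}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cp}{\mathbf{P}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dtop}{d_{top}}
\newcommand{\ddeg}{\lambda_1}
\newcommand{\rz}{\mathfrak{X}}

\title[Stable models and tropical orbits]{Stable models and tropical orbits\\ for rational surface maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F80 (primary), 14E05, 32H50, 37P50 (secondary)}

\begin{document}

\begin{abstract}
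We determine when a rational map of small topological degree on a complex projective surface can be made algebraically stable by modifying its domain. This is possible if and only if no orbit of a contracted curve accumulates at a non-periodic valuation of rational rank two. When it is impossible, the offending orbit follows divisors that are toric for some normal crossing boundary, as in the known examples. For maps of arbitrary topological degree, the only other conceivable obstruction is a Zariski dense orbit that meets the indeterminacy set infinitely often.

The main step is a `no wandering domains' theorem for the action of a surface map on divisorial valuations. We also construct maps without stable models that preserve neither a two form nor a fibration.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Much of what is known about the dynamics of a dominant rational map $f:X\tto X$ on a smooth complex projective surface begins with the action $f^*$ on divisor classes. This action is compatible with iteration when $f$ is \emph{algebraically stable}, i.e.\ when no curve is contracted to a point whose forward orbit meets the indeterminacy set $\ind(f)$. In that case the degrees $\deg(f^n) = (f^{n*}L\cdot L)$ relative to an ample divisor $L$ obey a linear recurrence, and the dynamical degree $\ddeg(f) = \lim\deg(f^n)^{1/n}$ is an algebraic integer. Stability is also the standing hypothesis in Sibony's construction of the Green current \cite{Sib99}, and in the work of Diller, Dujardin and Guedj \cite{DDG10} on maps of \emph{small topological degree} $\dtop(f)<\ddeg(f)$. One therefore wants to know when an unstable map can be repaired by blowing up.

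Diller and Favre \cite{DiFa01} showed that this can always be done if $f$ is birational. For non-invertible maps the positive results allow singular surfaces or passage to an iterate. They cover polynomial maps with $\ddeg^2>\dtop$ \cite{FaJo11}, skew products whose base has no superattracting cycle \cite{DeFa16,Bir24}, and most holomorphic germs \cite{GiRu21}. In the other direction, Favre \cite{Fav03} found monomial maps with no stable model. Diller and Lin \cite{DiLi16} extended his result to toric maps, those preserving $\frac{dx\wedge dy}{xy}$ up to scale. These include maps of small topological degree with transcendental $\ddeg$ \cite{BDJ20}. Birkett \cite{Bir24} added some skew products to the list. Diller and Roeder \cite{DiRo23,DiRo25} recovered much of the dynamical theory for toric maps by blowing up the corners of the toric boundary infinitely often.

Each of these results depends on an invariant structure: an open set, a fibration or a two form. Our aim is to identify the obstruction to stability when no such structure is given.

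To state the results, call a normal projective surface with a birational morphism onto $X$ a \emph{model}, and call a curve on any model a \emph{prime divisor}. The map $f$ acts on the valuations of $\C(X)$ and sends prime divisors to prime divisors. In particular a contracted curve has a well-defined forward orbit, whether or not it meets $\ind(f)$.

Now let $D$ be a simple normal crossing divisor on a smooth model. Borrowing a term from \cite{DiRo23}, we call the components of $D$, and all curves obtained by repeatedly blowing up its corners, \emph{poles} of $D$. A prime divisor $E$ centered at a corner $\{xy=0\}$ has a \emph{slope} $\ord_E(y)/\ord_E(x)$. Each irrational slope, and each side of a rational slope, determines a valuation that is centered at a corner however many corners are blown up. We call these valuations \emph{limit corners}. As $D$ varies, they are exactly the valuations of rational rank two. In the setting of \cite{DiRo23} they are the torus invariant points of the inverse limit of all toric surfaces. Near a limit corner, $f$ acts on slopes through an integer matrix. We say that a prime divisor is \emph{wild} if its orbit accumulates at a limit corner that is not periodic for $f$. For instance, every toric pole is wild for a toric map with irrational rotation number.

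\begin{thm}
\label{thm:mainA}
Let $f:X\tto X$ be a dominant rational map of small topological degree. Then the following are equivalent.
\begin{enumerate}
\item $f$ lifts to an algebraically stable map on some model.
\item For each curve $C\subset X$ contracted by $f$ and each non-zero rational function $\varphi$, the sequence $\ord_C(\varphi\circ f^n)$ eventually satisfies a linear recurrence with constant coefficients.
\item No curve contracted by $f$ is wild.
\end{enumerate}
The implications $(2)\Rightarrow(1)\Rightarrow(3)$ hold for every dominant rational map.
\end{thm}

There is no need to pass to an iterate, and the model has at worst rational singularities. It follows that if $f$ has small topological degree and $\ddeg(f)$ is not an algebraic integer, then some contracted curve is wild.

Theorem \ref{thm:mainA} rests on a description of the orbits of prime divisors. Call such an orbit \emph{tame} if it eventually consists of curves on a fixed model, or eventually has distinct point centers on a fixed model, or converges to a cycle of valuations. We show in \S\ref{sec:tame} that a stable model exists exactly when all contracted curves are tame.

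\begin{thm}
\label{thm:mainB}
Let $f:X\tto X$ be any dominant rational map and $E$ be a prime divisor that is not tame. Then at least one of the following holds.
\begin{enumerate}
\item $E$ is wild. Moreover, there are a simple normal crossing divisor $D$, a wild pole $F$ of $D$ and $m\geq 0$ such that for infinitely many $j$, the image $f^j(F)$ is a pole of $D$ and $f^{m+j}(E)$ either equals $f^j(F)$ or is centered at a non-corner point of $f^j(F)$.
\item The centers of the $f^n(E)$ are Zariski dense in $X$ and lie in $\ind(f)$ for infinitely many $n$.
\end{enumerate}
The second case cannot occur if $f$ has small topological degree, preserves a fibration, or restricts to an endomorphism of a non-empty Zariski open set.
\end{thm}

The first case is the picture familiar from \cite{DiRo23}: a contracted curve lands on a pole and is carried along by a piecewise projective map of a finite graph. In general this map is the first return map to the dual graph of $D$. It need not resemble a rotation, and it need not come from an invariant two form.

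\begin{thm}
\label{thm:mainC}
Let $A:\R^2\to\R^2$ be continuous and given on each cone of a finite rational fan by a non-singular integer matrix. Then some $f:\cp^2\tto\cp^2$ of small topological degree acts on monomial valuations by $A$. If $A$ is multiplication by $1+2i$, one can choose $f$ so that no iterate preserves a fibration, preserves a rational two form up to scale, or is birationally conjugate to an algebraically stable map on a smooth projective surface.
\end{thm}

The key to Theorem \ref{thm:mainB} is that, away from the poles of a suitable $D$, the space of valuations is a union of discs that $f$ maps onto discs while preserving log discrepancies. These discrepancies are positive integers, so along any orbit that stays on $D$ and avoids the poles, there are discs whose images never again contain a pole. We show that such a disc is either eventually periodic or attached to a divisor that keeps returning to the dual graph. The argument is modeled on Benedetto's theorem on non-archimedean wandering domains \cite{Ben05}, whose relevance to stability was discovered by DeMarco and Faber \cite{DeFa16}. Periodic discs are handled with a theorem of Gignac and Ruggiero \cite{GiRu21}. The trapping regions used to build stable models go back to Favre and Jonsson \cite{FaJo07}.

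To exclude the second case of Theorem \ref{thm:mainB} we use heights. The main tool is one of Xie's recursive inequalities \cite{Xie24}. The idea of comparing the growth of heights with the degree of $f$ on curves comes from work on the dynamical Mordell--Lang problem (see \cite{Xie14,XiYa25}).

Several issues remain. We expect that the second case of Theorem \ref{thm:mainB} never occurs, but we have not proved this when $\dtop(f)\geq\ddeg(f)$. So $(3)\Rightarrow(1)$ remains open for general maps in that range. We do not know whether the return times in the first case are bounded, nor when the stable model can be taken smooth.

The rest of the article is organized as follows.
\begin{itemize}
\item[\S\ref{sec:background}] collects facts about models, corners and discs.
\item[\S\ref{sec:tame}] relates tame orbits to stable models.
\item[\S\ref{sec:wandering}] describes orbits whose centers lie on a curve.
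\item[\S\ref{sec:heights}] gives the height argument and proves Theorem \ref{thm:mainB}.
\item[\S\ref{sec:recurrences}] treats linear recurrences and proves Theorem \ref{thm:mainA}.
\item[\S\ref{sec:examples}] proves Theorem \ref{thm:mainC} and answers two questions from \cite{DiRo23}.
\end{itemize}

\section{Background}
\label{sec:background}

Throughout, $X$ is a smooth complex projective surface, $f:X\tto X$ is a dominant rational map, and curves are irreducible. Our reference for valuations on surfaces is \cite{FaJo04}.

\subsection{Models and valuations}

We identify a prime divisor $E$ with its valuation $\ord_E$ and call $E$ \emph{exceptional} if its center on $X$ is a point. By Zariski's theory of complete ideals (see \cite{Spi90}), each finite set $S$ of exceptional divisors is the set of exceptional curves of exactly one model. We say that this model \emph{extracts} $S$. All models have rational singularities. We write $f_Y$ for the lift of $f$ to a model $Y$ and define algebraic stability of $f_Y$ just as on $X$.

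Let $\rz$ be the Riemann--Zariski space of all valuations of $\C(X)$ trivial on $\C$. We give it the constructible topology, generated by the sets of valuations centered in a given Zariski open or Zariski closed subset of a model. It is compact and Hausdorff. For a closed point $p$ of a model, $U(p)\subset\rz$ denotes the open and closed set of valuations centered at $p$. We call a valuation \emph{closed} if its center on every model is a closed point. The sets $U(p)$ containing it then form a neighborhood basis.

The formula $(f_*v)(\varphi) = v(\varphi\circ f)$ defines a continuous map $f:\rz\to\rz$ that preserves rational rank. If $E$ is a prime divisor, then $f_*\ord_E$ is a positive integer multiple of $\ord_{f(E)}$ for a prime divisor $f(E)$. We always write
$$
E_n := f^n(E),\qquad v_n := f^n_*\ord_E,
$$
and let $\Omega(E)\subset\rz$ be the set of cluster points of $(E_n)$. It is compact and forward invariant. Note that $f$ contracts only finitely many curves of $X$. So if $E$ is not preperiodic, either all but finitely many $E_n$ are curves of $X$, or all but finitely many are exceptional.

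\begin{lem}
\label{lem:zmt}
Let $Y$ and $Y'$ be models.
\begin{enumerate}
\item $f_Y$ is regular at $p$ with value $p'$ if and only if $f(U(p))\subset U(p')$.
\item Let $q\in Y'$. Suppose that every exceptional curve of $Y'$ through $q$ is a curve of $Y$, and that no curve of $Y$ lies in $U(q)$. Then $U(q) = U(p)$ for some $p\in Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Both follow from Zariski's Main Theorem. In (2), the hypotheses say that $Y'\tto Y$ contracts no curve through $q$ and does not blow up $q$. So it is an isomorphism near $q$.
\end{proof}

\subsection{Poles and corners}
\label{subsec:corners}

A \emph{pair} $(Y,D)$ is a smooth model with a simple normal crossing divisor that contains all exceptional curves. It \emph{dominates} $(Y_0,D_0)$ if $Y\to Y_0$ is a morphism embedding $Y\setminus D$ in $Y_0\setminus D_0$. A \emph{toroidal blowup} is a finite sequence of blowups at corners, with $D$ replaced each time by its reduced total transform. A \emph{pole} is a boundary component of a toroidal blowup, and a \emph{free point} is a smooth point of such a boundary. A \emph{limit corner} is a valuation centered at a corner of every toroidal blowup.

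Every valuation centered on $D$ is a pole, is a limit corner, or is centered at a unique free point. Poles and limit corners remain so for any dominating pair. A valuation is a limit corner of some pair if and only if it has rational rank two.

Let $p$ be a corner with local coordinates $x,y\in\C(X)$ such that $D=\{xy=0\}$. Each prime divisor in $U(p)$ has a slope $s = \ord(y)/\ord(x)$, and there is one pole for each positive rational slope. For an interval $I = (s_1,s_2)$ with rational endpoints $0\leq s_1<s_2$, the \emph{annulus}
$$
W(I) := \{v\in U(p): s_1v(x)<v(y)<s_2v(x)\}
$$
equals $U(q)$, where $q$ is the intersection of the poles of slopes $s_1$ and $s_2$ on a weighted blowup. Here the pole of slope $0$ is $\{x=0\}$.

Given a limit corner $\xi$, we can choose $p$ so that one of two things happens. Either $\xi$ is the monomial valuation with an irrational slope $s_0$, and the annuli with $s_0\in I$ form a neighborhood basis. Or $\xi$ is the rank two valuation given by the branch of $\{x=0\}$ at $p$, and the annuli with $I=(0,s_2)$ form a neighborhood basis. In the second case we set $s_0=0$ and say that the divisor $\{x=0\}$ \emph{underlies} $\xi$.

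Any non-zero rational function is a unit times a Laurent monomial in $x,y$ at all sufficiently deep corners containing $\xi$. So if $(x',y')$ are coordinates for the limit corner $f(\xi)$, there is an integer matrix $M$ such that
\begin{equation}
\label{eqn:monomial}
\bigl(v(x'\circ f),v(y'\circ f)\bigr) = M\bigl(v(x),v(y)\bigr)\qquad\text{for all $v$ near $\xi$}.
\end{equation}
It is non-singular because $f(\xi)$ takes rationally independent values on $x'$ and $y'$. Hence monomial valuations near $\xi$ with irrational slope have monomial images. By continuity in the slope, poles near $\xi$ map to poles.

\subsection{Discs}

Fix a pair $(Y_0,D_0)$. Let $p$ be a free point, lying on the pole $C=\{x=0\}$. The real semivaluations centered at $p$, normalized by $v(x)=1$, form together with $C$ a tree rooted at $C$. This is the relative valuative tree of \cite[\S3.9]{FaJo04}, or equivalently the open unit disc over $\C((x))$ with its boundary point.

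We call $U(p)$ a \emph{disc} with \emph{root} $C$. If $F\in U(p)$ is a prime divisor, let $Y_F$ be the result of extracting $F$ over $p$. For each $q\in F\subset Y_F$ not on the strict transform of $C$, we call $U(q)$ a \emph{disc} with \emph{root} $F$. Thus the discs rooted at $F$ correspond to the branches of the tree at $F$ that lead away from $C$. We write $F<E$ if $E$ lies in a disc rooted at $F$.

Let $B$ be a disc with root $F$, and let $v$ be a positive multiple of $\ord_E$ for some $E\in B$. We let $A_B(v)$ be the log discrepancy of $v$ with respect to $(Y_F,F)$. It is homogeneous in $v$. When $F=C$, we take $Y_F$ to be the surface carrying $p$.

\begin{lem}
\label{lem:discs}
Discs have the following properties.
\begin{enumerate}
\item Two discs are nested or disjoint. If $B\subsetneq B'$, then the root of $B$ lies in $B'$. If a prime divisor lies in $B'$, then so do all discs rooted at it.
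\item If $B\subsetneq B'$, then $0<A_B(v)<A_{B'}(v)$ for all divisorial $v$ in $B$.
\item Suppose $(Y,D)$ dominates $(Y_0,D_0)$ and $p$ is a free point of $D$ lying over $D_0$. Then $U(p)$ is a disc rooted at the pole through $p$, the two pairs define the same discs inside $U(p)$, and $A_{U(p)}(\ord_E)\in\Z$ for all $E\in U(p)$.
\item The poles of such a $D$ that lie in discs form finitely many totally ordered sets.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) holds in any rooted tree. For (2), let $\tau(v)$ be the log discrepancy of $v$ with respect to $(Y_0,D_0)$, divided by $v(x)$. Up to an additive constant this is the relative thinness of \cite[\S3.9]{FaJo04}, and it increases strictly away from the root. Pulling back $K_{Y_0}+D_0$ to $Y_F$ gives $A_B(v) = v(x)(\tau(v)-\tau(F))$, and (2) follows.

In (3), let $F$ be the pole through $p$. The natural map to $Y_F$ is an isomorphism near the smooth point $p$, and no other boundary curve passes through $p$. This gives all three assertions. Finally, the dual graph of $D$ meets finitely many of the trees attached to $D_0$, each in a finite subtree. This gives (4).
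\end{proof}

\begin{lem}
\label{lem:adapted}
There is a pair $(Y,D)$ dominating $(Y_0,D_0)$ with the following properties.
\begin{enumerate}
\item $f$ maps every pole of $D_0$ to a pole of $D$.
\item Suppose that $B$ is a disc with root $F$, that $B$ contains no pole of $D$, and that some valuation in $f(B)$ is centered on $D_0$. Then $f(B)$ is a disc with root $f(F)$, and $A_{f(B)}(f_*v) = A_B(v)$ for all divisorial $v$ in $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a pair $(Y^t,D^t)$ dominating $(Y_0,D_0)$ such that $f$ restricts to a finite \'etale map from an open subset of $Y_0\setminus D_0$ onto $Y^t\setminus D^t$. Blowing up further, we can assume that the image of every curve of $Y_0$ is a curve of $Y^t$. The normalization $\bar Y$ of $Y^t$ in the field extension given by $f$ then dominates $Y_0$. Let $Y^s$ be the minimal resolution of $\bar Y$ and $D^s$ be the preimage of $D^t$.

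By the local structure of covers branched along normal crossings \cite[III.5]{BHPV04}, the map $\bar Y\to Y^t$ is toric over corners, and it is $(x,y)\mapsto(x^e,y)$ in analytic coordinates over smooth points of $D^t$. The same holds over toroidal blowups of $Y^t$. Hence $f$ maps poles of $D^s$ to poles of $D^t$. It also maps each free point of $D^s$ to a free point of $D^t$, as the quotient by a cyclic group acting on $x$. Let $(Y,D)$ dominate both $(Y^s,D^s)$ and $(Y^t,D^t)$. Then (1) holds.

In (2), Lemma \ref{lem:discs} shows that $B=U(q)$ lies over a single free point of $D^s$. The conjugates of $F$ under the cyclic group all have the same value of $\tau$, so none lies in $B$. The surface extracting all of them is finite over the surface extracting $f(F)$. It follows that $f(B) = U(q')$ for a point $q'\in f(F)$, and that $U(q')$ is a disc for $D^t$. Near $q$ this finite map ramifies only along $F$, so it pulls $K+f(F)$ back to $K+F$. This proves the formula for log discrepancies. Since $f(B)$ lies over $D_0$, it is also a disc for $D_0$ by Lemma \ref{lem:discs}(3).
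\end{proof}

\section{Tame orbits and stable models}
\label{sec:tame}

\begin{defn}
\label{defn:tame}
A prime divisor $E$ is \emph{tame} if one of the following holds.
\begin{enumerate}
\item[(I)] On some model, $E_n$ is a curve for all large $n$.
\item[(II)] On some model, the centers of the $E_n$ for large $n$ are pairwise distinct closed points.
\item[(III)] For some $N\geq 1$, the sequence $(E_{nN})$ converges to a closed valuation. This valuation is then fixed by $f^N$.
\end{enumerate}
It is \emph{wild} if $\Omega(E)$ contains a limit corner that is not periodic.
\end{defn}

Conditions (I) and (II) persist on higher models, so tameness is unchanged if we blow up $X$. It is also unchanged if we replace $E$ by some $E_n$.

\begin{lem}
\label{lem:basic}
A tame divisor is not wild. A divisor that is tame for an iterate $f^N$ is tame for $f$.
\end{lem}

\begin{proof}
In cases (I) and (II), $\Omega(E)$ contains no closed valuation. In case (III) it is a periodic cycle. This proves the first assertion.

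The second is clear in cases (I) and (III). Suppose (II) holds for $f^N$ on $Y$. Choose $Y'$ so that $f^j:Y'\to Y$ is a morphism for $0\leq j<N$. The center of $E_n$ on $Y'$ determines the centers of $E_n,\dots,E_{n+N-1}$ on $Y$. So each point or curve of $Y'$ is a center only finitely often. For large $n$ the centers are therefore closed points outside $\ind(f_{Y'})$. They form an orbit of $f_{Y'}$ that is not preperiodic.
\end{proof}

\subsection{Periodic corners and regular orbits}

Let $\xi$ be a limit corner fixed by $g=f^N$. By \eqref{eqn:monomial}, $g$ acts on slopes near $s_0$ by a M\"obius transformation $\mu$ with rational coefficients, fixing $s_0$. An irrational fixed point of $\mu$ cannot be parabolic, and if $s_0=0$ only positive slopes matter. So there are three possibilities. We call $\xi$
\begin{itemize}
\item \emph{attracting} if $|\mu(s)-s_0|<|s-s_0|$ for all slopes $s\neq s_0$ near $s_0$;
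\item \emph{repelling} if the opposite inequality holds for all such $s$;
\item \emph{neutral} if $\mu^2$ is the identity.
\end{itemize}

\begin{lem}
\label{lem:corner}
Let $\xi\in\Omega(E)$ be a periodic limit corner. Then $\xi$ is not neutral. If it is attracting, then $E$ is tame. If it is repelling, then $E$ is wild.
\end{lem}

\begin{proof}
If $\xi$ is neutral, then a $g$-orbit of prime divisors that comes close to $\xi$ has at most two slopes from then on. So it cannot accumulate at $\xi$. If $\xi$ is attracting, such an orbit converges to $\xi$.

Suppose that $\xi$ is repelling and that $E$ is not wild. Any $g$-preimage of $\xi$ in $\Omega(E)$ is a limit corner, hence periodic, hence equal to $\xi$. Let $W$ be an annulus about $\xi$ on which the repelling inequality holds. By compactness there are $\epsilon>0$ and $n_1$ with the following property: if $n\geq n_1$ and $E_{n+N}$ lies in $W$ with slope within $\epsilon$ of $s_0$, then $E_n\in W$. The slope of $E_n$ is then even closer to $s_0$, and we can repeat the argument until the index drops below $n_1+N$. So the distance from these slopes to $s_0$ has a positive lower bound. This contradicts $\xi\in\Omega(E)$.
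\end{proof}

For a point $p$ on a normal surface, let $\mathcal V_p$ be the compact space of real semivaluations on the completed local ring that are centered at $p$ and take the value $1$ on the maximal ideal. It is a tree when $p$ is smooth or a rational singularity.

\begin{thm}[\cite{GiRu21}, Theorem B]
\label{thm:gr}
Let $g:(Y,p)\to(Y,p)$ be a dominant non-invertible holomorphic germ on a normal surface, and $g_\bullet$ be the induced continuous self-map of $\mathcal V_p$. Then there is a set $S\subset\mathcal V_p$, homeomorphic to a point, a closed interval or a circle, such that $g_\bullet$ restricts to a homeomorphism of $S$ and $g_\bullet^nv\to S$ for every quasimonomial $v\in\mathcal V_p$.
\end{thm}

\begin{prop}
\label{prop:regular}
Let $g$ be an iterate of $f$ and $p$ be a closed point of a model $Y$ whose forward orbit under $g_Y$ avoids $\ind(g_Y)$. Then every prime divisor $E\in U(p)$ is tame.
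\end{prop}

\begin{proof}
By Lemma \ref{lem:basic} we may work with $g$ or any of its iterates. If the orbit of $p$ is infinite, then (II) holds. So we may assume that $g$ fixes $p$.

If the germ is invertible, it lifts to the minimal resolution. There, either $E$ is a curve and so periodic, or its center has an infinite orbit, or its center is periodic. In the last case we blow up the cycle and repeat. The process ends because $E$ appears after finitely many blowups of its centers. Thus (I) or (II) holds.

Otherwise Theorem \ref{thm:gr} applies, and $S$ is a point or an interval. Replacing $g$ by $g^2$, we assume that $g_\bullet|_S$ is increasing. Let $\Lambda\subset S$ be the cluster set of $g^n(E)$ in $\mathcal V_p$, and let $r:\mathcal V_p\to S$ be the tree retraction.

We claim that $\Lambda$ is a point. If not, take any $s$ strictly between two points of $\Lambda$, and suppose for definiteness that $g_\bullet s\geq s$. The orbit enters the closed set $\{v:r(v)\geq s\geq r(g_\bullet v)\}$ infinitely often, so this set meets $\Lambda$. That forces $s\in\Lambda$ and $g_\bullet s=s$. Hence $\Lambda$ contains an interval of fixed points. An irrational monomial valuation in its interior is a neutral limit corner in $\Omega(E)$, contrary to Lemma \ref{lem:corner}.

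So $g^n(E)$ converges to some $v\in\mathcal V_p$. If $v$ is not divisorial, it has a closed center on every model, and the set of semivaluations with that center is open. Then (III) holds.

If $v$ is a prime divisor $F$, then $g(F)=F$, and we may assume that $g^n(E)\neq F$ for all $n$. On any smooth model containing $F$, the center of $g^n(E)$ for large $n$ is a point $q_n\in F$. Applying this to a model that resolves $g$, we find that $q_{n+1} = g|_F(q_n)$ for large $n$. If these points are distinct, then (II) holds. Otherwise $q_n$ is constant along an arithmetic progression. Along it, $g^n(E)$ converges to the rank two valuation given by $F$ and this point, and (III) holds.
\end{proof}

\subsection{Construction of stable models}

If $W=U(q)$ is a disc or an annulus, we let $\partial W$ denote the set of exceptional curves through $q$. It consists of at most the root, or the two bounding poles.

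\begin{lem}
\label{lem:trap}
Suppose that $E$ satisfies \textup{(III)}, with limit cycle $(\xi_j)_{j\in\Z/N}$, and let $V_j$ be a neighborhood of $\xi_j$. Then there are discs or annuli $W_j$ with $\xi_j\in W_j\subset V_j$ and $f(W_j)\subset W_{j+1}$. Moreover, each member of $\partial W_j$ either underlies $\xi_j$, or lies in $V_j$ and is mapped into $W_{j+1}\cup\partial W_{j+1}$.
\end{lem}

\begin{proof}
Suppose that $\xi_0$ is a limit corner. It is attracting by Lemmas \ref{lem:basic} and \ref{lem:corner}. Take a small annulus $W_0=W(I)$ about $\xi_0$ with $\mu(I)\subset I$. For $0<j<N$, let $W_j$ be the annulus given by the image of $I$ under \eqref{eqn:monomial} for $f^j$.

Otherwise choose $(Y_0,D_0)$ so that all $\xi_j$ are centered on $D_0$, and let $D$ be as in Lemma \ref{lem:adapted}. Each $\xi_j$ is centered at a free point of every dominating pair. So we may assume that $V_j$ is a disc containing no pole of $D$. Choose a free point $p$ of a high enough pair that $B=U(p)$ contains $\xi_0$ and $f^j(B)\subsetneq V_j$ for $0\leq j\leq N$. The sets $f^j(B)$ are discs with roots in $V_j$, and $f^N(B)$ and $B$ are nested. If $f^N(B)\supsetneq B$, then
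$$
A_B(v_{(n+1)N}) < A_{f^N(B)}(v_{(n+1)N}) = A_B(v_{nN})
$$
for all large $n$. This is impossible for positive integers. So $f^N(B)\subset B$, and we take $W_j=f^j(B)$ for $0\leq j<N$.
\end{proof}

\begin{thm}
\label{thm:stable}
The map $f$ lifts to an algebraically stable map on some model if and only if every curve of $X$ contracted by $f$ is tame.
\end{thm}

\begin{proof}
If $f_Y$ is algebraically stable, then each curve of $Y$ either satisfies (I) or has an iterate to which Proposition \ref{prop:regular} applies.

Conversely, suppose that all contracted curves are tame. Consider one that satisfies (II) on a model $Y'$, and let $\mathcal F$ be the set of exceptional curves of $Y'$ that contain infinitely many of its centers. A curve containing infinitely many of these centers is not contracted by $f_{Y'}$, and its image again contains infinitely many. So each member of $\mathcal F$ satisfies (I). Moreover, (II) still holds on the model that extracts only $\mathcal F$.

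Let $S_1$ be the set of exceptional divisors in the forward orbits of
\begin{itemize}
\item the contracted curves of type (I);
\item the members of the sets $\mathcal F$;
\item the divisors underlying the limit cycles of contracted curves of type (III).
\end{itemize}
The last are periodic, so $S_1$ is finite. Choose pairwise disjoint neighborhoods, all missing $S_1$, of the points in these limit cycles. Let $\mathcal W$ be the finite collection of discs and annuli given by Lemma \ref{lem:trap}, and let $Y_1$ extract $S_1$ and all $\partial W$ for $W\in\mathcal W$. By Lemma \ref{lem:zmt}, each $W\in\mathcal W$ equals $U(p)$ for some $p\in Y_1$.

Let $Q\subset Y_1$ consist of these points together with the centers of the type (II) orbits, from a time after which these centers are closed points outside $\ind(f_{Y_1})$. Then $f_{Y_1}$ is regular on $Q$ and maps $Q$ into itself. Put $\mathcal U=\bigcup_{p\in Q}U(p)$. Every contracted curve of type (II) or (III) eventually enters $\mathcal U$. Let $Y\to Y_1$ extract, in addition, the finitely many members of these orbits that precede their first entry. None lies in $\mathcal U$, so $Y\to Y_1$ is an isomorphism near $Q$, and $Q$ remains a forward invariant set of regular points for $f_Y$. By construction, the image of each curve of $Y$ is either a curve of $Y$ or an element of $\mathcal U$. Hence $f_Y$ is algebraically stable.
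\end{proof}

\section{Wandering discs and poles}
\label{sec:wandering}

This section contains the main step in the proof of Theorem \ref{thm:mainB}. Let $Z\subset X$ be a reduced divisor. Resolve it by blowing up points over $Z$, and let $(Y_0,D_0)$ be the resulting pair, with $D_0$ the preimage of $Z$. Discs will be taken relative to this pair, and $(Y,D)$ will be as in Lemma \ref{lem:adapted}.

\begin{thm}
\label{thm:wandering}
Suppose that $E$ is not tame and that every $E_n$ is centered on $Z$. Then there are a pole $F$ of $D$, an integer $m\geq0$ and an infinite set $J$ of indices such that for each $j\in J$, the divisor $F_j=f^j(F)$ is a pole of $D$, and $E_{m+j}$ either equals $F_j$ or is centered at a free point of $F_j$. Both $E$ and $F$ are wild.
\end{thm}

\begin{proof}
We first find $F$, $m$ and $J$ with $F$ not preperiodic. If infinitely many $E_n$ are poles, we take $F$ to be one of them. Otherwise, after discarding finitely many terms, each $E_n$ is centered at a free point $p_n$ of $D$. Let $C_n$ be the pole through $p_n$, and set
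$$
U_n:=U(p_n),\qquad a_n:=A_{U_n}(v_n)\in\Z_{>0}.
$$
Call a time $m$ \emph{regular} if $f^j(U_m)\subset U_{m+j}$ for all $j\geq 0$. The discs $U_n$ contain no poles. So for regular $m$, Lemma \ref{lem:adapted} shows that $f^j(U_m)$ is a disc with root $f^j(C_m)$.

There are infinitely many regular times. Indeed, for infinitely many $m$ we have $a_n\geq a_m$ for all $n\geq m$. Fix such an $m$, and suppose that $f^i(U_m)\subset U_{m+i}$ for $i<j$. Then $B=f^j(U_m)$ is a disc containing $E_{m+j}$, and $A_B(v_{m+j})=a_m$. If $B$ strictly contained $U_{m+j}$, Lemma \ref{lem:discs}(2) would give $a_{m+j}<a_m$. Hence $B\subset U_{m+j}$, and $m$ is regular by induction.

If $m$ is regular, Lemma \ref{lem:discs}(1) leaves two possibilities for each $j$:
\begin{equation}
\label{eqn:dichotomy}
f^j(U_m)=U_{m+j}\ \text{ and }\ f^j(C_m)=C_{m+j},\qquad\text{or}\qquad f^j(C_m)\in U_{m+j}.
\end{equation}
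In the first case $m+j$ is also regular.

We claim that for some regular $m$, the first case occurs for infinitely many $j$. Suppose not. Advancing each regular time to the last occurrence of the first case, we obtain infinitely many regular $m$ for which the second case holds for every $j\geq1$. For these $m$, the divisor $G_m:=f(C_m)$ satisfies
$$
G_m<E_{m+1}\qquad\text{and}\qquad f^j(G_m)\in U_{m+1+j}\quad\text{for all } j\geq0.
$$
By Lemma \ref{lem:adapted}(1), applied to $(Y,D)$, all the $G_m$ are poles of a single pair. So Lemma \ref{lem:discs}(4) gives $m\neq m'$ with $G_m\leq G_{m'}$. Then $E_{m'+1}$ lies in a disc $B$ rooted at $G_m$. Inductively, $f^j(B)$ is a disc rooted at $f^j(G_m)$, and it is therefore contained in $U_{m+1+j}$. As it contains $E_{m'+1+j}$, we infer that
$$
U_{m'+1+j}=U_{m+1+j}\qquad\text{for all }j\geq0.
$$
So $f^{|m-m'|}(U_n)\subset U_n$ for every large regular time $n$. By Proposition \ref{prop:regular} the divisor $E$ is tame. This contradiction proves the claim.

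Take $m$ as in the claim, put $F=C_m$, and let $J$ be the set of $j$ for which the first case of \eqref{eqn:dichotomy} holds. Suppose that $F$ is preperiodic. Then some $f^N$ fixes $F_j$ for some $j\in J$. The points $p_{m+j+iN}$, $i\geq 0$, all lie on $F_j$, and they form a regular orbit of $f^N$ on one toroidal blowup. Again Proposition \ref{prop:regular} makes $E$ tame. So $F$ is not preperiodic.

It remains to prove wildness. The distinct poles $F_j$, $j\in J$, cluster at a limit corner $\xi$ of $D$. On any toroidal blowup, $E_{m+j}$ and $F_j$ have the same center for all but finitely many $j\in J$. So $\xi\in\Omega(E)\cap\Omega(F)$. Since $E$ is not tame, Lemma \ref{lem:corner} shows that $\xi$ is either non-periodic or repelling. In either case both $E$ and $F$ are wild.
\end{proof}

The divisor $D$ generally has components that do not lie over $Z$. The next result shows that these cannot be solely responsible for wildness. Call a limit corner centered on $Z$ a \emph{transverse branch} if it has an underlying divisor that is a curve of $X$ not contained in $Z$. Any other limit corner centered on $Z$ is a limit corner for the total transform of $Z$ on some smooth model.

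\begin{prop}
\label{prop:transverse}
In Theorem \ref{thm:wandering}, $\Omega(E)$ contains a limit corner that is not a transverse branch.
\end{prop}

\begin{proof}
Suppose not. The poles of $D$ among the $F_j$ cluster only at points of $\Omega(E)$. So they cluster only at finitely many transverse branches $\beta$, and each $f(\beta)\in\Omega(E)$ is again a transverse branch.

Work at a deep corner containing $\beta$, with $\{x=0\}$ lying over $Z$ and $\{y=0\}$ the branch, and likewise for $f(\beta)$. In suitable analytic coordinates $f(x,y)=(x^a,x^by^c)$ with $a,c>0$. This is a polynomial map of the unit disc over $\C((x))$ followed by a cyclic quotient. Hence it maps discs onto discs and roots to roots.

For large $j$, the divisor $F_j$ lies either in one of these neighborhoods or in a disc without poles. So for large $j$, the map $f$ sends any disc rooted at $F_j$ that contains some $F_i$ onto a disc rooted at $F_{j+1}$. By Lemma \ref{lem:discs}(4), there are a large $j$ and $N\geq1$ such that $F_j$ and $F_{j+N}$ are comparable.

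If $F_j<F_{j+N}$, then $f^N$ maps the disc rooted at $F_j$ and containing $F_{j+N}$ into itself. If $F_j>F_{j+N}$, then the sequence $(F_{j+iN})$ decreases along a segment of a dual graph and converges to a limit corner. Either way $F$ is tame, contrary to Theorem \ref{thm:wandering}.
\end{proof}

As an illustration, we recover the existence of stable models proved in \cite{DeFa16,Bir24}. Those papers give more information about the resulting surfaces.

\begin{cor}
Suppose that $\pi:X\to \Gamma$ is a fibration and $\pi\circ f=\psi\circ\pi$, where $\psi:\Gamma\to\Gamma$ has no periodic critical point. Then $f$ lifts to an algebraically stable map on some model.
\end{cor}

\begin{proof}
Suppose that $E$ is not tame. By Proposition \ref{prop:regular} its centers return infinitely often to a point of $\ind(f)$. So they eventually lie on the union $Z$ of the fibers over a cycle $\gamma$ of $\psi$. Since $\psi$ is unramified along $\gamma$, the integer $v_n(\pi^*\gamma)$ is eventually constant. Hence the $E_n$ have only finitely many slopes at any crossing of two components of a total transform of $Z$. This contradicts Proposition \ref{prop:transverse}. So all prime divisors are tame, and Theorem \ref{thm:stable} applies.
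\end{proof}

\section{Heights and small topological degree}
\label{sec:heights}

Let $k\subset\C$ be a finitely generated field over which $X$, $f$ and an ample divisor $L$ are defined. We use Weil heights if $k$ is a number field and Moriwaki's heights \cite{Mor00} in general. Thus each divisor class on a projective variety over $\bar k$ has a height function, defined up to a bounded error. Heights are additive, compatible with morphisms, and bounded below outside the stable base locus. For an ample class, only finitely many points of bounded degree over $k$ have bounded height. We let $h\geq0$ be a height for $L$.

Call a curve $C\subset X$ \emph{wandering} if its iterates are pairwise distinct curves of $X$.

\begin{prop}
\label{prop:heights}
Suppose that $\dtop(f)<\ddeg(f)$. Let $C$ be a wandering curve and $V\subsetneq X$ be Zariski closed. Then for all but finitely many $z\in C\cap X(k)$, the forward orbit of $z$ avoids $\ind(f)$ and meets $V$ only finitely often.
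\end{prop}

\begin{proof}
Enlarging $k$, we assume that $C$ and $V$ are defined over $k$. Since $\ddeg^2>\dtop$, the main theorem of \cite{BFJ08} gives $\deg(f^n)\sim b\ddeg^n$ for some $b>0$. So we can fix an iterate $g=f^N$ whose topological degree $d$ satisfies
$$
\deg(g^2)>8d\deg(g).
$$
On a smooth model that resolves $g$ and $g^2$, consider the nef classes $\alpha=g^{2*}L+dL$ and $\beta=4d\,g^*L$. We have
$$
\alpha^2\geq 2d\deg(g^2)>16d^2\deg(g)=2(\alpha\cdot\beta).
$$
So $\alpha-\beta$ is big, by Siu's criterion \cite[Theorem 2.2.15]{Laz04}. This is the surface case of the recursive inequalities in \cite{Xie24}. Choose a reduced divisor $B\subset X$ that contains the image of the stable base locus of $\alpha-\beta$, and also every point whose $f$-orbit meets $\ind(f)\cup V$ within $2N$ steps. Then there is a constant $c$ such that
\begin{equation}
\label{eqn:grow}
h(g^2x)\geq 4d\,h(gx)-d\,h(x)-c\qquad\text{for } x\notin B.
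\end{equation}

Next fix $\ell$ with $2^\ell\geq (L\cdot B)+2$. The points $x$ whose orbit is defined for $\ell N$ steps and for which $g^\ell(x)\in B$ lie on finitely many curves that $g^\ell$ maps into $B$, apart from a finite set. Each of these curves is contracted by $g^\ell$ or mapped with degree at most $d^\ell$. So on its normalization, $g^{\ell*}L$ has degree at most $d^\ell(L\cdot B)$. Heights for divisors of positive degree on a curve are bounded below. Hence there is a constant $c'$ such that
\begin{equation}
\label{eqn:land}
h(g^\ell x)\leq\bigl(d^\ell(L\cdot B)+1\bigr)h(x)+c'\qquad\text{whenever } g^\ell(x)\in B.
\end{equation}

Fix $H>\max\{c,c',0\}$ and write $z_n=g^n(z)$. Call $n$ \emph{good} for $z$ if the $f$-orbit of $z$ is defined up to $z_{n+1}$, and
$$
h(z_n)\geq H,\qquad h(z_{n+1})\geq 2d\,h(z_n).
$$
Suppose that $n-\ell,\dots,n$ are all good. Then $h(z_n)\geq(2d)^\ell h(z_{n-\ell})$, so \eqref{eqn:land} shows that $z_n\notin B$. By \eqref{eqn:grow},
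$$
h(z_{n+2})\geq(4d-\tfrac12)h(z_{n+1})-c\geq 2d\,h(z_{n+1}),
$$
and $n+1$ is good too. Thus if $\ell+1$ consecutive indices are good, then $z_n\notin B$ for all later $n$, and the conclusion holds for $z$.

Finally, let $d_n\geq1$ be the degree of $g^{n*}L$ on the normalization of $C$. For large $n$ the curve $g^n(C)$ is not contained in $B$. Intersecting its strict transform with $\alpha-\beta$ gives $d_{n+2}\geq 4d\,d_{n+1}-d\,d_n$. The integers $d_n$ cannot decrease forever, so there is an $n_1$ such that $d_{n+1}\geq 3d\,d_n$ for all $n\geq n_1$. For each such $n$, both $h(z_n)$ and $h(z_{n+1})-2d\,h(z_n)$ are heights for ample divisors on the normalization of $C$. So $n_1,\dots,n_1+\ell$ are good for all but finitely many $z\in C\cap X(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mainB}]
Since $E$ is not tame, the center of $E_n$ on $X$ is a closed point $x_n$ for all large $n$. By Proposition \ref{prop:regular}, $x_n\in\ind(f)$ infinitely often. If the centers are not Zariski dense, then Theorem \ref{thm:wandering} gives the first conclusion. It remains to exclude Zariski density in the three cases listed.

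Suppose that $f$ has small topological degree. Choose $k$ so that $E$ is defined over $k$. Then all $x_n$ lie in $X(k)$. Immediately after a visit to $\ind(f)$, the center lies on one of the finitely many curves $C\subset f(\ind(f))$. It then moves by $x_{n+1}=f(x_n)$ until the next visit. There are three possibilities for $C$.
\begin{itemize}
\item The iterates of $C$ form a finite set of curves of $X$. Then the excursion stays on these curves.
\item Some iterate of $f$ contracts $C$ to a point. Then the excursion stays on finitely many curves until it reaches that point. Any remaining part is a fixed finite orbit segment.
\item $C$ is wandering. Then Proposition \ref{prop:heights} allows only finitely many starting points, hence finitely many excursions.
\end{itemize}
So all $x_n$ lie in a proper Zariski closed set.

If $f$ preserves a fibration, we may blow up $X$ to make the fibration a morphism. Since $(x_n)$ takes some value twice, its projection to the base is preperiodic. So the $x_n$ lie in finitely many fibers. If $f$ restricts to an endomorphism of a Zariski open set, then no $x_n$ lies in that set, since otherwise all later centers would avoid $\ind(f)$.
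\end{proof}

\section{Linear recurrences}
\label{sec:recurrences}

Say that a prime divisor $E$ is \emph{linearly recurrent} if for every non-zero $\varphi\in\C(X)$, the sequence $v_n(\varphi)=\ord_E(\varphi\circ f^n)$ eventually satisfies a linear recurrence with constant coefficients.

\begin{prop}
\label{prop:lrtame}
For any dominant $f$, a linearly recurrent divisor is tame.
\end{prop}

\begin{proof}
The sequences $(v_n(\varphi))$ form a group. It is closed under termwise minima, because for all but countably many $t\in\C$ we have $v_n(\varphi+t\psi)=\min\{v_n(\varphi),v_n(\psi)\}$ for every $n$. By the Skolem--Mahler--Lech theorem, the zero set of a linear recurrence sequence is eventually periodic. Applying this to positive and negative parts, we see that the sign of each sequence $v_n(\varphi)$ is eventually periodic.

Let $p$ be a closed point of a model, and choose generators $\varphi_i$, vanishing at $p$, for the coordinate ring of an affine neighborhood. Then $E_n\in U(p)$ if and only if all $v_n(\varphi_i)>0$. So the set of visits to $U(p)$ is eventually periodic.

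We show next that $E$ is not wild. Let $\xi\in\Omega(E)$ be a limit corner of a pair $(Y,D)$, centered at a corner $p$ with coordinates $(x,y)$. Choose a period $N$ for the visits to $U(p)$. Replacing $N$ by a multiple, we assume that the $N$th powers of the non-zero characteristic roots of $v_n(x)$ and $v_n(y)$, and of their absolute values, generate a torsion free group. Fix a residue class mod $N$ along which $E_n\in U(p)$ eventually, and a positive rational number $t=a/b$.

We claim that the sign of $u_n=v_n(y^b/x^a)$ is eventually constant along this class. Reindex the class by $i\geq0$. Unless $u_i$ is eventually zero, we have
$$
u_i=i^eR^i\bigl(T(\omega^i)+o(1)\bigr),
$$
where $R>0$, $\omega$ generates a dense subgroup of a compact torus, and $T$ is a non-zero real trigonometric polynomial on that torus. The torus is connected by our choice of $N$. So $\omega^i$ is dense along every arithmetic progression. If $u_i$ were non-negative along one progression and non-positive along another, then $T$ would vanish. As the sign is eventually periodic, the claim follows.

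Thus along each such class, the slope of $E_n$ is eventually above, below or equal to any given rational number. It is either eventually constant, or else $E_n$ converges to a limit corner of $D$. So $\xi$ is the limit along one of these classes, and $f^N(\xi)=\xi$.

Now suppose that $E$ is not tame. Its centers on $X$ return infinitely often to some $q\in\ind(f)$, and by the above they do so with bounded gaps. So they eventually lie in the total images of $q$ under finitely many iterates, and they are not Zariski dense. By Theorem \ref{thm:mainB}, $E$ is wild. This is a contradiction.
\end{proof}

\begin{prop}
\label{prop:tamelr}
If $f$ has small topological degree, then a tame divisor is linearly recurrent.
\end{prop}

\begin{proof}
In case (I), either $E$ is preperiodic, so that eventually $v_{n+N}=ev_n$ for fixed $N$ and $e$, or $v_n(\varphi)=0$ for large $n$.

In case (II), take the model $Y$ to be smooth and the centers to be defined over $k$. The curves of $Y$ containing infinitely many centers form a forward invariant set. None of them is wandering, by Proposition \ref{prop:heights} applied on $Y$ with $V=C$. If there are no such curves, then $v_n(\varphi)=0$ for large $n$. Otherwise the centers eventually move along a cycle of curves $C_i$ and avoid any given finite set. When the center of $E_n$ lies on $C_i$ and $n$ is large, we have
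$$
v_n(\varphi)=\ord_{C_i}(\varphi)\,v_n(C_i)\qquad\text{and}\qquad v_{n+1}(C_{i+1})=e_i\,v_n(C_i),
$$
where $e_i$ is the ramification index along $C_i$. This gives a recurrence.

In case (III) it suffices to treat $v_{nN}(\varphi)$, since we may replace $\varphi$ by $\varphi\circ f^j$. If the limit $\xi$ is a limit corner, then $v_{nN}(\varphi)$ is eventually a fixed linear form in $(v_{nN}(x),v_{nN}(y))$, and this vector evolves by the matrix \eqref{eqn:monomial} for $f^N$. Otherwise choose $\psi$ with $\xi(\psi)>0$, and a pair whose boundary contains the divisors of $\varphi$, $\psi$ and $\psi\circ f^N$. Then $\xi$ is centered at a free point, at which all three functions are units times powers of one coordinate. So $v_{nN}(\psi)$ is eventually a geometric sequence, and $v_{nN}(\varphi)$ is eventually proportional to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mainA}]
By Theorem \ref{thm:stable}, condition (1) says that all contracted curves are tame. So for any dominant $f$, Proposition \ref{prop:lrtame} gives $(2)\Rightarrow(1)$, and Lemma \ref{lem:basic} gives $(1)\Rightarrow(3)$. If $f$ has small topological degree, then Theorem \ref{thm:mainB} gives $(3)\Rightarrow(1)$, and Proposition \ref{prop:tamelr} gives $(1)\Rightarrow(2)$.
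\end{proof}

By the last assertion of Theorem \ref{thm:mainB}, conditions (1) and (3) are also equivalent for all maps that preserve a fibration, and for all maps that restrict to an endomorphism of a non-empty Zariski open set.

\section{Examples}
\label{sec:examples}

For $w\in\R^2$, let $\nu_w$ be the monomial valuation on $\C(x,y)$ with $(\nu_w(x),\nu_w(y))=w$. Rational rays correspond to the poles of the toric boundary.

\begin{proof}[Proof of Theorem \ref{thm:mainC}]
Each coordinate of $A$ is a difference of two concave, piecewise linear, integral functions. So it has the form $w\mapsto\nu_w(R_i)$ for a rational function $R_i$. Multiplying by $(y-1)/(y-2)$ if necessary, we assume that $R_1$ depends on $y$. Put $f_0=(R_1,R_2)$. If $w$ has irrational slope, then so does $Aw$. Hence $f_0$ is dominant and $f_{0*}\nu_w=\nu_{Aw}$. By continuity this holds for all $w$. Now set
$$
\sigma(x,y)=\Bigl(x,\,y\,\frac{x^r-1}{x^r-2}\Bigr),\qquad g=\sigma\circ f_0,\qquad f=t\cdot g,
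$$
where $r$ is a large integer and $t\in(\C^*)^2$ is general. Both $\sigma$ and translation by $t$ are birational and fix every $\nu_w$. So $f$ acts on monomial valuations by $A$, and $\dtop(f)=\dtop(f_0)$.

Below, $c$ denotes constants independent of $r$. We have $\deg f\leq cr$. Let $\ell,\ell'$ be general lines. The cycle $g_*\ell$ meets $\{y=0,\ x\in\C^*\}$ in at least $r-c$ points, so its Newton polygon has a horizontal edge at least that long. The curve $g^{-1}(\ell')$ meets a general vertical line in at least $r-c$ points of the torus, so its Newton polygon has height at least $r-c$. By Bernstein's theorem \cite{Ber75}, $t\cdot g_*\ell$ and $g^{-1}(\ell')$ meet in at least $(r-c)^2$ points of the torus, counted with multiplicity. Since $t$ is general, none of these is an indeterminacy point of $f$ or the image of a contracted curve. Hence $\deg f^2\geq(r-c)^2$. Xie's inequality
$$
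\ddeg(f)\geq\frac{\deg f^2}{4\deg f},
$$
valid for all dominant rational surface maps \cite{Xie24}, now shows that $f$ has small topological degree for large $r$.

Let $A$ be multiplication by $1+2i$, whose argument is an irrational multiple of $\pi$. We take $f_0$ to be $(x,y)\mapsto\bigl(x\frac{x-1}{x-2},y\bigr)$ followed by the monomial map with matrix $A$. A surface map that preserves a fibration has $\dtop\geq\ddeg$ by the product formula \cite{DiNg11}. So no iterate of $f$ preserves one.

Let $X$ be a smooth projective surface birational to $\cp^2$. At least one toric pole is a curve of $X$, since a cycle of curves cannot be contracted to a smooth point. Only finitely many are. So for each $N$, one of them is contracted by $f^N$. Its orbit accumulates at every irrational direction, and none of these is periodic. By Theorem \ref{thm:mainA}, $f^N$ is not algebraically stable on $X$.

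Finally, suppose that $f^{N*}\eta$ is proportional to $\eta=u\,\frac{dx\wedge dy}{xy}$. The ramification formula gives $\nu_{A^Nw}(u)=\nu_w(u)$. Since $A^{-N}$ is a contraction, $\nu_w(u)=0$ for all $w$. So $\eta$ has a simple pole along every toric pole. On all but finitely many of them its residue is a non-zero multiple of $dz/z$, where $z$ is a toric coordinate.

Let $(C_n)_{n\in\Z}$ be the orbit of the pole $C_0=\{y=0\}$. For large multiples $n$ of $N$, the map $f^{2n}:C_{-n}\to C_n$ pulls $dz/z$ back to a multiple of $dz/z$. So only $0$ and $\infty$ map into $\{0,\infty\}$. But each map $C_j\to C_{j+1}$ is surjective and sends $\{0,\infty\}$ into $\{0,\infty\}$, and $C_0\to C_1$ also sends the point $x=1$ there. This is a contradiction.
\end{proof}

\begin{rem}
Diller and Roeder \cite{DiRo23} ask whether the tropicalization of a toric map must be a homeomorphism, and whether every toric map is a composition of monomial and birational toric maps. The answer to both is no. The level curves of $u=x+y+1/(xy)$ form an elliptic pencil, and a base point provides an origin. Let $f$ be multiplication by $m\geq2$ on its members. We have $\eta=\frac{dx\wedge dy}{xy}=du\wedge\omega$, where $\omega$ is holomorphic on the general member. So $f^*\eta=m\eta$, while $\dtop(f)=m^2$. By \cite[\S4]{DiRo23}, the tropicalization of $f$ is a covering of degree $m^2/m=m$. Compositions of monomial and birational toric maps give coverings of degree one.
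\end{rem}

\end{document}
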